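\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Nonuniqueness for superlinear Hamiltonians]{Nonuniqueness of solutions of Hamilton--Jacobi equations with smooth superlinear Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study uniqueness of continuous viscosity solutions of the equation $u_t+H(t,x,Du)=0$ when the Hamiltonian grows quadratically, but is not convex and satisfies no structure condition. We show that uniqueness fails. In every dimension $n\geq2$ there is a smooth periodic Hamiltonian, uniformly as close to $|p|^2$ as one wishes, for which the problem with zero initial data has infinitely many solutions. These solutions can have any prescribed modulus of continuity weaker than Lipschitz, which is optimal. In dimension $n\geq6$ uniqueness fails even for Hamiltonians $h(p+A(t,x))$ with $h$ smooth and $A$ continuous.
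\end{abstract}

\maketitle

\section{Introduction}

\noindent The Cauchy problem for the Hamilton--Jacobi equation
\begin{equation}\label{hj}
\begin{array}{rll}
u_t+H(t,x,Du)=0&\text{in}&(0,1)\times\R^n,\\
u(0,x)=g(x)&\text{in}&\R^n,
\end{array}
\end{equation}
has at most one viscosity solution, provided that $H$ is continuous and satisfies the structure condition
\begin{equation}\label{sc}
|H(t,x,p)-H(t,y,p)|\leq\omega\big(|x-y|(1+|p|)\big)
\end{equation}
with some modulus $\omega$; see \cite{BCD,Ba,CIL,CL}. Continuity alone is not enough. Crandall--Lions \cite{CL} showed this for the transport equation $u_t+b(x)u_x=0$, where non-uniqueness is inherited from the ordinary differential equation $\dot x=b(x)$.

\vspace{2mm}
Coercivity of $H$ in $p$ is the usual substitute for \eqref{sc}. If $H$ is coercive and independent of $t$, then Lipschitz data give a Lipschitz solution, and a Lipschitz solution is unique for every continuous Hamiltonian. The argument extends to Hamiltonians with suitable Lipschitz dependence on $t$; see \cite{Ba}. Earlier work on coercive equations with stronger coupling between $t$ and $p$, such as Forcadel--Imbert--Monneau \cite{FIM}, also restricts the dependence on time.

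\vspace{2mm}
Without such a restriction, superlinear growth still has a strong regularizing effect. Assume only that
\begin{equation}\label{growth}
\Lambda^{-1}|p|^2-\Lambda\leq H(t,x,p)\leq\Lambda|p|^2+\Lambda .
\end{equation}
Cannarsa--Cardaliaguet \cite{CC} and Cardaliaguet--Silvestre \cite{CSi} proved H\"older estimates which do not depend on the regularity of $H$, and Cardaliaguet--Porretta--Tonon \cite{CPT} proved Sobolev estimates. The H\"older estimates give compactness, and hence existence of solutions for continuous $H$. If $H$ is also convex in $p$, then the solution is the value function of a variational problem and is unique; see Section~\ref{convex}. The remaining question is the following one.
\begin{center}
\emph{Does \eqref{growth} imply uniqueness for a continuous nonconvex Hamiltonian?}
\end{center}
We have not found an answer in the literature. The example in \cite{CL} is not coercive, and the example of Misztela \cite{Mi} concerns lower semicontinuous solutions and a convex Hamiltonian.

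\vspace{2mm}
In this paper we show that the answer is negative, even under much stronger assumptions. In Theorem~\ref{main1} the Hamiltonian is of class $C^\infty$, satisfies
\[
\big|H(t,x,p)-|p|^2\big|\leq\varepsilon,\qquad |D_pH(t,x,p)|\leq C(1+|p|),
\]
and the initial function is zero. In Theorem~\ref{main2} the variables $(t,x)$ enter only through a continuous shift of the gradient. Both results are at the border of the known uniqueness theorems; see Remarks~\ref{rem1} and~\ref{rem2}.

\vspace{2mm}
Two solutions can separate only where their gradients are unbounded. Therefore we first construct a function $v$ such that $v_t+|Dv|^2$ is uniformly small, while $|Dv|$ tends to infinity along a whole curve $x=\gamma(t)$. For this we use the one-dimensional corrugation of Nash \cite{Na} and Kuiper \cite{Ku}, in the form described by Conti--De Lellis--Sz\'ekelyhidi \cite{CDS}. It increases the speed of a plane curve while hardly moving the curve. No test function touches $v$ on the limit curve, so the equation imposes nothing there. Next, we change the Hamiltonian slightly near the graph of $Dv$, in such a way that characteristics leave the curve. Then the values of a solution on the curve can be prescribed.

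\vspace{2mm}
The paper is organized as follows. Section~\ref{hyp} lists the hypotheses and the classical facts that we need. Section~\ref{convex} treats convex Hamiltonians for comparison. The main results are stated in Section~\ref{results} and proved in Sections~\ref{constr} and~\ref{proofs}. Section~\ref{final} contains concluding remarks.

\section{Hypotheses and background material}\label{hyp}

\noindent We call a function \emph{periodic} if it is periodic in each of the variables $x_1,\dots,x_n$ with a common period, which is the same for all functions in one statement. We use the following hypotheses on $H:[0,1]\times\R^n\times\R^n\to\R$.
\begin{enumerate}[leftmargin=14mm]
\item[\textbf{(H1)}] $H$ is continuous and periodic.
\item[\textbf{(H2)}] $H$ satisfies \eqref{growth} with some $\Lambda\geq1$.
\item[\textbf{(H3)}] $H$ is differentiable in $p$ and $|D_pH(t,x,p)|\leq C(1+|p|)$.
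\end{enumerate}

Let $u$ be a continuous periodic function on $[0,1]\times\R^n$. It is a \emph{subsolution} if $\varphi_t+H(t,x,D\varphi)\leq0$ at every local maximum point of $u-\varphi$ in $(0,1)\times\R^n$, for every $\varphi\in C^1$. A \emph{supersolution} is defined with local minima and the opposite inequality. A \emph{solution} is both. The following comparison theorem is classical.

\begin{Th}[\cite{BCD,Ba,CL}]\label{comp}
Assume \textup{(H1)}. Let $u$ be a subsolution and $v$ a supersolution with $u(0,\cdot)\leq v(0,\cdot)$. Then $u\leq v$, provided that either \eqref{sc} holds or one of the functions $u$, $v$ is Lipschitz continuous.
\end{Th}

We recognize our solutions by means of a simple observation.

\begin{Lem}\label{touch}
Let $u$ be continuous and periodic, and let $S$ be a closed set. Assume that $u$ is a $C^1$ solution of the equation outside $S$, and that for all $(t,x)\in S$
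\begin{equation}\label{steep}
\limsup_{y\to x}\frac{u(t,y)-u(t,x)}{|y-x|}=+\infty,\qquad
\liminf_{y\to x}\frac{u(t,y)-u(t,x)}{|y-x|}=-\infty .
\end{equation}
Then $u$ is a solution.
\end{Lem}

\begin{proof}
By \eqref{steep}, the function $u-\varphi$ has no local extremum on $S$ for any $\varphi\in C^1$. At a local extremum outside $S$ the derivatives of $u$ and $\varphi$ coincide.
\end{proof}

\section{The convex case}\label{convex}

\noindent In this section we recall why convex Hamiltonians need no structure condition. The argument is standard. We include it to show that nonconvexity is essential in our results.

\begin{Prop}\label{cvx}
Assume \textup{(H1)}, \textup{(H2)}, and let $H$ be convex in $p$. Then for every continuous periodic $g$ the problem \eqref{hj} has at most one solution.
\end{Prop}

\begin{proof}
Let $L(t,x,\cdot)$ be the Legendre--Fenchel conjugate of $H(t,x,\cdot)$. It is continuous in all variables and has quadratic growth. We put
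\[
V(t,x)=\inf\Big\{g(y(0))+\int_0^tL(s,y(s),\dot y(s))\,ds\ \Big|\ y\in W^{1,2},\ y(t)=x\Big\}
\]
and show that every solution $u$ equals $V$.

Let $y$ be a $C^1$ arc on $[0,1]$. Since $H(t,x,p)\geq\dot y(t)\cdot p-L(t,x,\dot y(t))$, the function $\tilde u(t,x)=u(t,x+y(t))$ is a subsolution of $\tilde u_t=L(t,x+y(t),\dot y(t))$. By Theorem~\ref{comp},
\[
u(t,y(t))\leq g(y(0))+\int_0^tL(s,y(s),\dot y(s))\,ds .
\]
The right side is continuous in the norm of $W^{1,2}$, and $C^1$ arcs are dense. Hence $u\leq V$.

Let $H_j=\max\{H,\,2\Lambda|p|^2-j\}$. This Hamiltonian is convex and does not depend on $(t,x)$ for large $|p|$, so it satisfies \eqref{sc}. Let $L_j$ be its conjugate and $V_j$ the corresponding value function. Then $V_j$ solves \eqref{hj} with $H_j$. This is classical for Lipschitz data \cite{CS}, and the general case follows by uniform approximation of $g$ and $H_j$. Since $H_j\geq H$, Theorem~\ref{comp} gives $u\geq V_j$.

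Finally, $L_j\uparrow L$ and $L_j(t,x,\xi)\geq|\xi|^2/(8\Lambda)-\Lambda$. Thus minimizing arcs $y_j$ for $V_j(t,x)$ converge, along a subsequence, weakly in $W^{1,2}$ and uniformly to an arc $y$. By weak lower semicontinuity,
\[
\lim_{j\to\infty}V_j(t,x)\geq g(y(0))+\int_0^tL_i(s,y(s),\dot y(s))\,ds\quad\text{for every }i.
\]
Letting $i\to\infty$ we obtain $u\geq V$.
\end{proof}

\section{Main results}\label{results}

\noindent Below, $C$ and $c$ denote positive absolute constants. We write $z=(t,x)$, and $x'=(x_1,x_2)$. For $\eta>0$ let $\mathcal F_\eta$ be the set of all $\Phi\in C^\infty(\R)$ such that $\Phi=0$ on $(-\infty,\frac12]$ and $|\Phi'|\leq\eta$.

\begin{Th}[\textbf{Nonuniqueness}]\label{main1}
Let $n\geq2$ and $\varepsilon\in(0,1]$. Let $\beta:(0,\infty)\to[1,\infty)$ be nonincreasing with $\beta(0+)=\infty$. Then there exist a periodic Hamiltonian $H\in C^\infty([0,1]\times\R^n\times\R^n)$, a number $\eta\geq c\varepsilon$ and a continuous curve $\gamma:[0,1]\to\R^2$ with the following properties.
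\begin{enumerate}[leftmargin=14mm]
\item[\textup{\textbf{(A1)}}] $\big|H(t,x,p)-|p|^2\big|\leq\varepsilon$ and $|D_pH(t,x,p)|\leq C(1+|p|)$ for all $(t,x,p)$.
\item[\textup{\textbf{(A2)}}] For every $\Phi\in\mathcal F_\eta$ the problem \eqref{hj} with $g=0$ has a solution $u_\Phi$, depending only on $(t,x')$, such that
\[
u_\Phi(t,\gamma(t))-u_0(t,\gamma(t))=\Phi(t)\quad\text{for all }t\in[0,1].
\]
\item[\textup{\textbf{(A3)}}] $|u_\Phi(z)-u_\Phi(z')|\leq C\,|z-z'|\,\beta(|z-z'|)$ for all $z\neq z'$ and $\Phi\in\mathcal F_\eta$.
\item[\textup{\textbf{(A4)}}] Each $u_\Phi$ is smooth outside the periodic copies of $\{x'=\gamma(t),\ t\geq\frac12\}$.
\end{enumerate}
\end{Th}

Property (A1) implies (H2) and (H3). Property (A2) says that the set of solutions with zero data is infinite-dimensional. By (A3) the solutions can be taken H\"older continuous with every exponent less than one, and even log-Lipschitz.

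\begin{Rem}\label{rem1}
The modulus in (A3) is optimal. By Theorem~\ref{comp}, uniqueness holds as soon as one solution is Lipschitz continuous. The size of the non-uniqueness is optimal too. Indeed, apply Theorem~\ref{comp} with the Hamiltonian $|p|^2$. If (A1) holds, then $u-\varepsilon t$ is a subsolution and $u+\varepsilon t$ is a supersolution for every solution $u$. Thus two solutions with the same data differ by at most $2\varepsilon$, while those in (A2) differ by $c\varepsilon$.
\end{Rem}

\begin{Rem}\label{rem2}
Let $\vartheta:[0,\infty)\to[1,\infty)$ tend to infinity, however slowly. The function $H-|p|^2$ is bounded, and it is uniformly continuous on sets where $p$ is bounded. Hence there is a modulus $\omega$ such that
\[
|H(z,p)-H(z',p)|\leq\omega(|z-z'|)\,\vartheta(|p|).
\]
With a bounded function $\vartheta$ this inequality would imply \eqref{sc} and uniqueness. So superlinear growth does not compensate for any unbounded weight.
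\end{Rem}

In the second theorem the Hamiltonian is built from a fixed function of the gradient and a continuous coefficient.

\begin{Th}[\textbf{Continuous shift of the gradient}]\label{main2}
Let $n\geq6$ and $\varepsilon\in(0,1]$. There exist $h\in C^\infty(\R^n)$ and a continuous periodic map $A:[0,1]\times\R^n\to\R^n$ such that
\[
\big|h(p)-|p|^2\big|\leq\varepsilon,\qquad|Dh(p)|\leq C(1+|p|),\qquad|A|\leq\varepsilon,
\]
and the problem
\[
u_t+h\big(Du+A(t,x)\big)=0,\qquad u(0,\cdot)=0,
\]
has two different solutions. Both satisfy \textup{(A3)} with a prescribed function $\beta$.
\end{Th}

By Proposition~\ref{cvx}, the equation $u_t+|Du+A(t,x)|^2=0$ has at most one solution for every continuous periodic $A$. Thus uniqueness for this equation is destroyed by an arbitrarily small smooth change of $|p|^2$ which does not depend on $(t,x)$.

\section{An approximate solution with infinite gradient along a curve}\label{constr}

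\noindent In this section $x\in\R^2$. We identify $\R^2$ with $\mathbb C$, and a dot denotes the Euclidean inner product. We write $a\asymp b$ if $cb\leq a\leq Cb$, and
\[
\Res[u]=u_t+|Du|^2 .
\]
We fix the function $\beta$ and a number $\eta\in(0,\eta_0]$, where $\eta_0$ is a sufficiently small absolute constant. In any dimension, $\chi$ denotes a fixed smooth function with values in $[0,1]$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$.

\subsection{Corrugated curves}
For small $a\geq0$ let
\[
J(a)=\frac1{2\pi}\int_0^{2\pi}e^{ia\sin s}\,ds=1-\frac{a^2}4+O(a^4),\qquad
\Gamma(a,s)=\frac{e^{ia\sin s}}{J(a)}-1 .
\]
The function $J$ is real and decreasing near $0$. The function $\Gamma(a,\cdot)$ has mean zero, and $|\Gamma|+|\Gamma_s|\leq Ca$. We define numbers
\[
\rho_0=\eta,\qquad m_k=1+\rho_k,\qquad\alpha_k=\eta/m_{k-1}^2,\qquad\rho_k=\rho_{k-1}/J(\alpha_k).
\]
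Then $m_{k-1}<m_k\leq2m_{k-1}$. Moreover, $\rho_k\to\infty$. Otherwise $\alpha_k$ would be bounded from below, and $\rho_k$ would grow geometrically. Let $t_k=\frac12-2^{-k-2}$.

\begin{Lem}\label{curves}
There exist smooth maps $P_k:[0,1]\to\R^2$ and numbers $d_k>0$, with $P_0\equiv(\eta,0)$ and $d_0=1$, such that for $\gamma_k(t)=\int_0^tP_k(s)\,ds$ and all $k\geq1$ we have the following.
\begin{enumerate}[leftmargin=14mm]
\item[\textup{\textbf{(P1)}}] $P_k=P_{k-1}$ on $[0,t_{k-1}]$.
\item[\textup{\textbf{(P2)}}] $|P_{k-1}|\leq|P_k|\leq\rho_k$ on $[0,1]$, and $|P_k|=\rho_k$ on $[t_k,1]$.
\item[\textup{\textbf{(P3)}}] $|P_k-P_{k-1}|\leq C\eta/m_k$, $\ |\dot P_k|\leq C\eta/d_k$, $\ |\gamma_k-\gamma_{k-1}|\leq C\eta\,d_k/m_k^2$.
\item[\textup{\textbf{(P4)}}] $d_k\leq d_{k-1}/100$ and $\beta(d_k)\geq m_k^2$.
\end{enumerate}
\end{Lem}

\begin{proof}
Suppose that $P_{k-1}$ is defined. Choose a smooth function $a_k:[0,1]\to[0,\alpha_k]$ equal to $0$ on $[0,t_{k-1}]$ and to $\alpha_k$ on $[t_k,1]$. For a large number $\lambda$ we put
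\[
F(t,s)=P_{k-1}(t)\,\Gamma(a_k(t),s),\qquad P_k(t)=P_{k-1}(t)+F(t,\lambda t),\qquad d_k=m_k/\lambda ,
\]
where the first product is the complex one. Then $|P_k|=|P_{k-1}|/J(a_k)$, which gives (P1) and (P2). We have
\[
|F|+|F_s|\leq C\rho_{k-1}\alpha_k\leq C\eta/m_k .
\]
This is the first inequality in (P3). The second one holds for large $\lambda$, because $\dot P_k-\lambda F_s(t,\lambda t)$ is bounded independently of $\lambda$.

Let $F^1(t,\cdot)$ be the primitive of $F(t,\cdot)$ with mean zero. Then $|F^1|\leq C\eta/m_k$ and
\[
\gamma_k(t)-\gamma_{k-1}(t)=\frac1\lambda F^1(t,\lambda t)-\frac1\lambda\int_0^tF^1_t(\tau,\lambda\tau)\,d\tau .
\]
The function $F^1_t(\tau,\cdot)$ also has mean zero, so the last integral tends to $0$ uniformly in $t$ as $\lambda\to\infty$. Thus the third inequality in (P3) holds for large $\lambda$, and so does (P4). Note that the constants do not depend on $k$.
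\end{proof}

The curves $\gamma_k$ converge uniformly to a continuous curve $\gamma$. We put
\[
S=\{(t,\gamma(t))\mid t\in[\tfrac12,1]\},\qquad\Omega=([0,1]\times\R^2)\setminus S .
\]
For $k\geq1$ we define two tubes and a cut-off function by
\begin{gather*}
U_k=\{|x-\gamma_{k-1}(t)|<2d_k\},\qquad U_k'=\{|x-\gamma_{k-1}(t)|<d_k\},\\
\chi_k(t,x)=\chi\big((x-\gamma_{k-1}(t))/d_k\big).
\end{gather*}
Let $U_0=[0,1]\times\R^2$. By (P3) and (P4), the closure of $U_{k+1}$ is contained in $U_k'$, and the intersection of all the tubes is the graph of $\gamma$. Moreover,
\begin{equation}\label{cut}
|D\chi_k|\leq C/d_k,\qquad|\partial_t\chi_k|\leq Cm_k/d_k .
\end{equation}

\subsection{The approximate solution}

\begin{Prop}\label{approx}
There exists a continuous function $v$ on $[0,1]\times\R^2$, vanishing for $t$ near $0$ and for $|x|\geq8$, with the following properties.
\begin{enumerate}[leftmargin=14mm]
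\item[\textup{\textbf{(V1)}}] $v$ is smooth in $\Omega$, and $|\Res[v]|\leq C\eta$ there.
\item[\textup{\textbf{(V2)}}] $|Dv(z)|\to\infty$ as $z\in\Omega$ approaches $S$.
\item[\textup{\textbf{(V3)}}] $1+|Dv|\asymp m_k$ on $(U_k\setminus U_{k+1})\cap\{t\geq\frac12\}$, for all $k\geq0$.
\item[\textup{\textbf{(V4)}}] $v$ satisfies \eqref{steep} at every point of $S$.
\item[\textup{\textbf{(V5)}}] $|v(z)-v(z')|\leq C\,|z-z'|\,\beta(|z-z'|)$ for all $z\neq z'$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $\ell_k(t,x)=P_k(t)\cdot(x-\gamma_k(t))$. Since $\dot\gamma_k=P_k$, we have
\begin{equation}\label{ell}
D\ell_k=P_k,\qquad\partial_t\ell_k=-|P_k|^2+\dot P_k\cdot(x-\gamma_k).
\end{equation}
Fix a smooth function $\theta(t)$ equal to $0$ near $t=0$ and to $1$ for $t\geq\frac18$. We define
\[
v_0=\theta(t)\,\chi(x/4)\,\ell_0,\qquad v_k=v_{k-1}+\chi_k\,\delta_k,\qquad\text{where }\ \delta_k=\ell_k-\ell_{k-1}.
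\]
The first derivatives of $v_0$ are bounded by $C\eta$. By (P1), $\delta_k=0$ for $t\leq t_{k-1}$. In particular, $v_k=v_0$ for $t\leq\frac14$. By induction, for $t\geq\frac18$ we have
\begin{equation}\label{local}
v_k=(1-\chi_k)\,\ell_{k-1}+\chi_k\,\ell_k\ \text{ on }U_k,\qquad v_k=\ell_k\ \text{ on }U_k' .
\end{equation}

We estimate $v_k$ on $U_k\cap\{t\geq\frac18\}$, where $k\geq1$. By (P3) and the identity
\[
\delta_k=(P_k-P_{k-1})\cdot(x-\gamma_{k-1})-P_k\cdot(\gamma_k-\gamma_{k-1})
\]
we get $|\delta_k|\leq C\eta\,d_k/m_k$. The latter, together with \eqref{cut}, \eqref{local} and (P3), implies that
\begin{equation}\label{grad}
|Dv_k-P_k|\leq C\eta/m_k .
\end{equation}
Hence both $|Dv_k|^2$ and $|P_{k-1}|^2$ differ from $|P_k|^2$ by at most $C\eta$. For $j\in\{k-1,k\}$ we have $|\dot P_j|\leq C\eta/d_k$ and $|x-\gamma_j|\leq3d_k$. Therefore, by \eqref{ell},
\[
\partial_tv_k=(1-\chi_k)\,\partial_t\ell_{k-1}+\chi_k\,\partial_t\ell_k+\delta_k\,\partial_t\chi_k=-|P_k|^2+O(\eta).
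\]
Thus $|\Res[v_k]|\leq C\eta$ on this set. Outside it $v_k$ coincides with $v_{k-1}$, together with the derivatives. So the errors do not accumulate, and on all of $[0,1]\times\R^2$ we have
\begin{equation}\label{all}
|\Res[v_k]|\leq C\eta,\qquad|Dv_k|\leq Cm_k,\qquad|\partial_tv_k|\leq Cm_k^2 .
\end{equation}
The functions $v_k$ converge uniformly to a function $v$, and
\begin{equation}\label{tail}
|v-v_k|\leq C\eta\,d_{k+1}.
\end{equation}

Every point of $\Omega$ has a neighbourhood in which $v=v_k$ for all large $k$. Indeed, either the point lies off the graph of $\gamma$, or it has $t<\frac12$. Hence (V1) follows from \eqref{all}. Property (V3) follows from \eqref{grad} and (P2), because $Dv=Dv_k$ outside $U_{k+1}$.

To prove (V2), note that $U_k\cap\{t>t_k\}$ is a neighbourhood of $S$. At any of its points in $\Omega$, the vector $Dv$ is within $C\eta$ of $P_j(t)$ for some $j\geq k$, by \eqref{grad}. By (P2) we have $|P_j(t)|\geq\rho_k$, and $\rho_k\to\infty$.

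To prove (V4), fix $t\geq\frac12$. Let $x=\gamma(t)$ and $y_\pm=x\pm\frac12d_kP_k(t)/\rho_k$. The points $(t,x)$ and $(t,y_\pm)$ belong to $U_k'$. By \eqref{local} and \eqref{tail},
\[
\frac{v(t,y_\pm)-v(t,x)}{|y_\pm-x|}=\pm\rho_k+O(1).
\]
We let $k\to\infty$.

Finally, let $d_{k+1}\leq|z-z'|<d_k$ with $k\geq1$. By \eqref{all} and \eqref{tail} we have $|v(z)-v(z')|\leq Cm_k^2|z-z'|$, and $m_k^2\leq\beta(|z-z'|)$ by (P4). If $|z-z'|\geq d_1$, then we argue in the same way with $v_0$. This proves (V5).
\end{proof}

\subsection{Travel time from the curve}
The next function measures the time needed to reach a point from $S$ when moving with speed comparable to $1+|Dv|$. Let $\Omega_+=\Omega\cap\{t\geq\frac12\}$.

\begin{Lem}\label{theta}
There exists a function $\Theta:[\frac12,1]\times\R^2\to[0,\infty)$ with the following properties.
\begin{enumerate}[leftmargin=14mm]
\item[\textup{\textbf{(T1)}}] $\Theta$ is $C$-Lipschitz, vanishes exactly on $S$, and $\Theta\geq1$ for $|x|\geq8$.
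\item[\textup{\textbf{(T2)}}] $\Theta$ is smooth in $\Omega_+$, where $|\Theta_t|\leq C$ and $(1+|Dv|)\,|D\Theta|\asymp1$.
\end{enumerate}
\end{Lem}

\begin{proof}
We first regularize the distance from the curve. Let
\[
r_0=|x-\gamma_0(t)|,\qquad r_k=(1-\chi_k)\,r_{k-1}+\chi_k\,|x-\gamma_k(t)| .
\]
We put $r=r_k$ outside $U_{k+1}$ and $r=0$ on $S$. Then $r$ is smooth in $\Omega_+$. On $U_k'\setminus U_{k+1}$ we have $r=|x-\gamma_k|$. On $U_k\setminus U_k'$ we have
\[
r=|x-\gamma_{k-1}|+\chi_k\big(|x-\gamma_k|-|x-\gamma_{k-1}|\big),\qquad|x-\gamma_{k-1}|\geq d_k .
\]
By (P3), the difference in the bracket is at most $C\eta d_k$ in modulus, and its gradient is at most $C\eta$. In view of \eqref{cut} and (P2), on $U_k\setminus U_{k+1}$ we obtain
\begin{equation}\label{dist}
\tfrac12\leq|Dr|\leq2,\qquad|r_t|\leq Cm_k,\qquad r\geq d_{k+1}.
\end{equation}
This holds for all $k\geq0$. If $k\geq1$, then also $r\leq3d_k$ on this set. In particular, $r$ is continuous.

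Choose a smooth nondecreasing function $\psi$ on $(0,\infty)$ such that $\psi(d_k)=1/m_k$ for all $k$, and $\psi=1/m_0$ on $[1,\infty)$. Since $m_k\leq2m_{k-1}$, we have $\psi(r)\asymp1/m_k$ on $U_k\setminus U_{k+1}$. We define
\[
\Theta=\int_0^r\psi(s)\,ds .
\]
Then (T2) follows from \eqref{dist} and (V3). The function $\Theta$ is continuous, vanishes on $S$, and has derivatives bounded by $C$ outside $S$. Hence it is $C$-Lipschitz on every segment. Finally, $\Theta\geq(r-1)/2$ and $r=r_0$ outside $U_1$, which completes the proof of (T1).
\end{proof}

\section{Proofs of the main results}\label{proofs}

\noindent We keep the notation of Section~\ref{constr}. For $\Phi\in\mathcal F_\eta$ we define
\[
u_\Phi=v+\Phi(t-\Theta)\ \text{ for }t\geq\tfrac12,\qquad u_\Phi=v\ \text{ for }t\leq\tfrac12 .
\]
The difference $u_\Phi-v$ is $C$-Lipschitz. It vanishes outside the set $\{\Theta<t-\frac12\}$ and equals $\Phi(t)$ on the graph of $\gamma$. Therefore $u_\Phi$ is smooth in $\Omega$, vanishes for $t=0$ and for $|x|\geq8$, and satisfies (V4) and (V5).

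Let $\kappa_\Phi=\Phi'(t-\Theta)$ in $\Omega_+$ and $\kappa_\Phi=0$ in the rest of $\Omega$. In $\Omega_+$ we have
\begin{equation}\label{res}
Du_\Phi=Dv-\kappa_\Phi D\Theta,\qquad\Res[u_\Phi]=\Res[v]+G(z,\kappa_\Phi),
\end{equation}
where
\[
G(z,\kappa)=\kappa\,(1-\Theta_t-2\,Dv\cdot D\Theta)+\kappa^2|D\Theta|^2 .
\]
By (T2),
\begin{equation}\label{G}
|G(z,\kappa)|\leq C|\kappa|\quad\text{and}\quad|G_\kappa(z,\kappa)|\leq C\qquad\text{for }|\kappa|\leq1.
\end{equation}

We need one more cut-off function. Let $\zeta_0:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. We put $\zeta=\zeta_0\big((t-\frac12)/\Theta\big)$ in $\Omega_+$ and $\zeta=0$ in the rest of $\Omega$. Then $\zeta$ is smooth in $\Omega$. It vanishes near every point of $\Omega$ with $t\leq\frac12$, and for $|x|\geq8$. Moreover, $\zeta=1$ wherever $\kappa_\Phi\neq0$. A product containing the factor $\zeta$ is understood to be zero where $\zeta=0$.

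\subsection{Proof of Theorem \ref{main1}}
First let $n=2$. Choose $\sigma\in C^\infty(\R)$ such that $\sigma(s)=s$ for $|s|\leq\eta$, $|\sigma|\leq2\eta$ and $|\sigma'|\leq1$. For $z\in\Omega_+$ we put
\[
K(z,p)=\sigma\Big(\frac{(Dv(z)-p)\cdot D\Theta(z)}{|D\Theta(z)|^2}\Big).
\]
We define the Hamiltonian by
\[
H(z,p)=|p|^2-\chi\big(p-Dv(z)\big)\Big(\Res[v](z)+\zeta(z)\,G\big(z,K(z,p)\big)\Big)\quad\text{for }z\in\Omega,
\]
and by $H(z,p)=|p|^2$ for $z\in S$.

The function $H$ is smooth on $\Omega\times\R^2$. By (V2), for every $M$ there is a neighbourhood of $S$ on which $H(z,p)=|p|^2$ for all $|p|\leq M$. Thus $H$ is smooth everywhere.

By (V1) and \eqref{G} we have $\big|H-|p|^2\big|\leq C\eta$. By (T2) we have $|D_pK|\leq1/|D\Theta|\leq C(1+|Dv|)$. Moreover, $|Dv|\leq|p|+2$ on the support of $\chi(p-Dv)$. Hence $|D_pH|\leq C(1+|p|)$. So (A1) holds if $\eta=c\varepsilon$.

Let $\Phi\in\mathcal F_\eta$. In $\Omega_+$ we have $|Du_\Phi-Dv|\leq C\eta\leq1$ and $K(z,Du_\Phi)=\kappa_\Phi$. Since $G(z,0)=0$, and $\zeta=1$ wherever $\kappa_\Phi\neq0$, the equalities \eqref{res} give
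\[
\partial_tu_\Phi+H(z,Du_\Phi)=\Res[u_\Phi]-\Res[v]-G(z,\kappa_\Phi)=0 .
\]
In the rest of $\Omega$ we have $u_\Phi=v$ and $\zeta=0$, so the equation holds there too.

For $|x|\geq8$ we have $H=|p|^2$ and $u_\Phi=0$. Therefore we can extend $H$ and $u_\Phi$ periodically from the square $[-10,10]^2$. By Lemma~\ref{touch}, each $u_\Phi$ is a solution. Properties (A2)--(A4) were verified at the beginning of this section.

If $n>2$, then we take the Hamiltonian $H(t,x',p')+p_3^2+\dots+p_n^2$ and regard $u_\Phi$ as a function independent of $x_3,\dots,x_n$. Lemma~\ref{touch} applies again. \qed

\subsection{Proof of Theorem \ref{main2}}
It suffices to consider $n=6$, since further variables can be added as above. We write the gradient variable as $(p,q)\in\R^2\times\R^4$ and identify $\R^4$ with $\mathbb C^2$. Let
\[
\jp p=\sqrt{1+|p|^2},\qquad N=\eta^{-1/2},\qquad E(p)=\big(e^{iN\jp pp_1},\,e^{iN\jp pp_2}\big).
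\]
Then $|E|^2=2$. The derivative of the map $p\mapsto\jp pp$ is a symmetric matrix between $\jp pI$ and $2\jp pI$. In particular, $|DE(p)|\leq CN\jp p$.

Fix $\Phi\in\mathcal F_\eta$ with $\Phi(1)\neq0$, and write $\kappa=\kappa_\Phi$. In $\Omega$ we put
\[
p^0=Dv,\qquad p^1=Du_\Phi,\qquad y_0=-\frac{\Res[v]}{\jp{p^0}},\qquad y_1=-\frac{\Res[u_\Phi]}{\jp{p^1}} .
\]
We look for a small map $q:\Omega\to\R^4$ such that
\begin{equation}\label{system}
q\cdot E(p^0)=y_0,\qquad q\cdot E(p^1)=y_1 .
\end{equation}

Since $|p^1-p^0|\leq C\eta$, we have $\jp{p^1}\leq2\jp{p^0}$, and $|y_0|+|y_1|\leq C\eta/\jp{p^0}$ by (V1) and \eqref{G}. In $\Omega_+$ we consider the quotients
\[
Y=\frac{y_1-y_0}{\kappa},\qquad\Delta=\frac{E(p^1)-E(p^0)}{\kappa}.
\]
By \eqref{res}, the numerators are smooth functions of $(z,\kappa)$ which vanish for $\kappa=0$. So both quotients extend smoothly to the points where $\kappa=0$. By (V1), (T2) and \eqref{G} we have $|Y|\leq C/\jp{p^0}$. By (T2),
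\[
N\,\big|\jp{p^1}p^1-\jp{p^0}p^0\big|\asymp N\,|\kappa|\,\jp{p^0}\,|D\Theta|\asymp N|\kappa|\leq\sqrt\eta .
\]
Thus the phases in $E(p^1)$ and $E(p^0)$ differ by less than $1$. It follows that $|\Delta|\asymp N$, and that the vector $\Sigma=E(p^0)+E(p^1)$ satisfies $|\Sigma|\geq1$ in all of $\Omega$. Since $|E|$ is constant, $\Sigma$ is orthogonal to $\Delta$. We define
\[
q=(y_0+y_1)\,\frac{\Sigma}{|\Sigma|^2}+\zeta\,Y\,\frac{\Delta}{|\Delta|^2}.
\]
Then $q\cdot\Sigma=y_0+y_1$ and $q\cdot(E(p^1)-E(p^0))=y_1-y_0$, because $\zeta=1$ wherever $\kappa\neq0$. This is \eqref{system}. Moreover, there is an absolute constant $C_1$ such that
\begin{equation}\label{small}
\jp{p^0}\,|q|\leq\delta,\qquad\jp{p^1}\,|q|\leq\delta,\qquad\text{where }\ \delta=C_1\sqrt\eta .
\end{equation}
The map $q$ is smooth in $\Omega$ and vanishes for $|x|\geq8$. By \eqref{small} and (V2) it becomes continuous when we put $q=0$ on $S$.

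Now we define
\[
h(p,q)=|p|^2+\big(1-\chi(q/\delta)\big)|q|^2+\chi\big(\jp pq/\delta\big)\,\jp p\,q\cdot E(p).
\]
This function is smooth, and $\big|h-|p|^2-|q|^2\big|\leq C\delta$. On the support of the last term we have $\jp p|q|\leq2\delta$. Hence the gradient of this term is bounded by $C(1+\delta N)\jp p\leq C\jp p$. So $h$ satisfies the required inequalities if $\eta$ is small.

We extend $q$, $v$ and $u_\Phi$ periodically, and regard them as functions on $[0,1]\times\R^6$ which do not depend on $x_3,\dots,x_6$. Let $A=(0,q)$. Then $A$ is continuous and $|A|\leq\delta$. By \eqref{small} and \eqref{system}, outside the periodic copies of $S\times\R^4$ we have
\[
h(Dv+A)=|p^0|^2+\jp{p^0}\,q\cdot E(p^0)=|Dv|^2-\Res[v]=-v_t .
\]
In the same way $h(Du_\Phi+A)=-\partial_tu_\Phi$. By Lemma~\ref{touch}, both $v$ and $u_\Phi$ are solutions with zero initial data. They satisfy (A3), and they are different because $\Phi(1)\neq0$. \qed

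\section{Concluding remarks}\label{final}

\noindent For continuous Hamiltonians with quadratic growth, uniqueness is guaranteed by the structure condition \eqref{sc}, by the existence of a Lipschitz solution, or by convexity. Theorem~\ref{main1} gives a single example which misses each of these three conditions by an arbitrarily small margin and has infinitely many solutions. In particular, no interior estimate weaker than a Lipschitz bound can lead to a uniqueness theorem for the whole class (H1)--(H3).

\vspace{2mm}
Two related questions are not answered here. The corrugation rotates the velocity of the curve, so our construction needs two space variables and says nothing about $n=1$. Also, Theorem~\ref{main2} covers Hamiltonians $h(p+A(t,x))$, but not those of the form $a(t,x)h(p)$ or $h(p)+b(t,x)\cdot p$. We do not know whether uniqueness can fail for these forms when $h$ is superlinear and nonconvex and the coefficients are continuous.

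\end{document}
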